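\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\tr}{\mathrm{tr}}

\numberwithin{equation}{section}
\newtheoremstyle{paren}{0.4cm}{0.4cm}{\itshape}{}{}{}{ }
{\textbf{(#2)}\ \textsc{#1:}}
\theoremstyle{paren}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newenvironment{Pf}[1][Proof]{\par\noindent\textsc{#1:} }
{\quad$\blacksquare$\par\vspace{0.4cm}}

\title{Lefschetz pencils and conformal blocks at every level}
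\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For every closed symplectic four-manifold $X$ and every level $k$, we decide whether the monodromy of a Lefschetz pencil of large even degree acts irreducibly on the $SU(2)$ conformal blocks of the fibre. For odd $k$ there are exactly $|H^1(X;\zz/2\zz)|$ irreducible summands, and the action on the $SO(3)$ blocks is dense in the projective unitary group, whatever the fundamental group of $X$. In large genus, this extends the density theorem of Larsen and Wang for mapping class groups from prime to arbitrary odd $k+2$.
\end{abstract}

\section{Introduction}

This paper studies the composite of two constructions. (i) A Lefschetz pencil $f$ on a closed symplectic four-manifold $X$ has a monodromy representation $\rho_{X,f}$, from a free group to the mapping class group $\Gamma_g$ of the fibre. (ii) At each level $k\geq1$, the $SU(2)$ conformal blocks carry a projective unitary representation $\rho_{SU(2),k}$ of $\Gamma_g$. For odd $k$ this is the tensor product of a representation $\rho_{SO(3),k}$ and one of dimension $2^g$ with finite image.
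\medskip

Smith \cite{Sm} proved that $\rho_{SU(2),1}\circ\rho_{X,f}$ is irreducible if $X$ is simply connected and not spin and $f$ is obtained by degree doubling. He expected the same whenever $k+2$ is prime. We remove the hypotheses on $X$ and treat all levels. Throughout, $f$ is the double of a pencil $f_0$ which has $n$ base-points and at least one non-separating vanishing cycle. The Donaldson pencils of large even degree are all of this form, and $n$ tends to infinity with the degree.

\begin{Thm}\label{main}
There are constants $N(k)$, independent of $X$, such that the following hold when $n\geq N(k)$.

(A) If $k$ is odd, $\rho_{SU(2),k}\circ\rho_{X,f}$ is the sum of exactly $|H^1(X;\zz/2\zz)|$ irreducible representations, pairwise inequivalent and of equal dimension.

(B) If $k\geq3$ is odd, $\rho_{SO(3),k}\circ\rho_{X,f}$ has dense image in the projective unitary group.

(C) If $k$ is even, $\rho_{SU(2),k}\circ\rho_{X,f}$ is irreducible if and only if $k=2$, $H^1(X;\zz/2\zz)=0$, and either $X$ is not spin or $n\equiv2\pmod 4$.

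\noindent For (C), and for (A) when $k+2$ is prime, it suffices that $n\geq5$.
\end{Thm}

\noindent Result (A) contains Smith's irreducibility theorem and confirms his expectation. The proof also gives a statement about the whole mapping class group.

\begin{Cor}\label{mcg}
If $k\geq3$ is odd and $g>N(k)$, the representation $\rho_{SU(2),k}$ of $\Gamma_g$ is irreducible and $\rho_{SO(3),k}$ has dense image.
\end{Cor}

\noindent For $k+2$ prime and $g\geq2$, irreducibility is due to Roberts \cite{Ro} and density to Larsen and Wang \cite{LW}. Detcherry, Godfard and Santharoubane \cite{DGS} have extended the latter to punctured surfaces, again for primes. For composite $k+2$, irreducibility is known in the presence of a suitably coloured boundary component \cite{KS}, and in certain genera when $k+2$ is a product of two primes \cite{Ko}. As far as we know, (\ref{mcg}) is new for general odd $k$.

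The closest result on pencils is that of Banerjee and Salter \cite{BS}. They identify the monodromy group of any sufficiently ample linear system on a \emph{simply connected projective} surface with a higher spin mapping class group. This has finite index in $\Gamma_g$, so with \cite{LW} it gives (B) for such surfaces when $k+2$ is prime, in odd degrees as well as even and uniformly in $k$. The symplectic analogue is posed as a question in \cite{BS}, and without simple connectivity the index can be infinite \cite{Ba1}. A classical counterpart of (B) for all projective surfaces, namely ergodicity on character varieties, was proved by Banerjee \cite{Ba2}. We do not determine the monodromy group, and our constants $N(k)$ are not explicit. The Brill--Noether half of Smith's theorem is not considered here.

Section 2 describes the fibre of $f$ as a double cover and collects facts on conformal blocks. Section 3 computes the algebra generated by the curve operators of the vanishing cycles, which settles (A) for $k+2$ prime, and then proves (C). For composite $k+2$ the eigenvalues of a Dehn twist no longer distinguish the colours. Section 4 recovers the curve operators from averages of many mapping classes, by a law of large numbers in a braided category, and proves (B) and the rest of (A).

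%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}

Perturb and rescale the symplectic form so that its class is integral. For large $\kappa$, Donaldson's pencil $f_0$ of degree $\kappa$ \cite{Do} is the pull-back of a pencil of lines under an $n$-fold branched covering $\pi:X\to\pp^2$. We use the doubling construction of Auroux and Katzarkov \cite[\S\S1.2, 1.3, 4]{AK}. One arranges that, outside an arbitrarily small ball, the branch curve is a union of lines through the centre $o$ of the ball. The \emph{double} $f$ is the pull-back of a generic pencil of conics, perturbed to separate the critical values. Its critical points lie over the nodes of the singular conics, over the tangencies of conics with the lines, and over the ball, where they reproduce the critical points of $f_0$. For large $\kappa$ the double is Donaldson's pencil of degree $2\kappa$.

Write $C$ and $\Sigma$ for the fibres of $f_0$ and $f$, and $G\subset\Gamma_g$ for the image of $\rho_{X,f}$. For any pencil, $H_1(X)$ is the quotient of the first homology of the fibre by the vanishing cycles. So $f_0$ has a non-separating vanishing cycle once $b_1(C)>b_1(X)$.

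If $p:\Sigma\to C$ is a double cover with branch set $B$, an \emph{arc} means an embedded path $\alpha\subset C$ which joins two distinct points of $B$ and otherwise avoids $B$. Its preimage $\tilde\alpha$ is a simple closed curve, and the half-twist along $\alpha$ lifts to the Dehn twist in $\tilde\alpha$. The following is the part of the doubling formula that we need.

\begin{Prop}\label{double}
There is a double cover $p:\Sigma\to C$ branched over a set $B$ of $2n$ points, and a graph $\Lambda\subset C$ with vertex set $B$, whose edges are arcs and whose complement is a union of discs. The cover is trivial off any spanning tree of $\Lambda$. The group $G$ contains the twists in the following curves, and every vanishing cycle of $f$ is in the $G$-orbit of one of them:

(a) the curves $\tilde e$, for $e$ an edge of $\Lambda$;

(b) one lift of each vanishing cycle of $f_0$. If such a cycle separates $C$, it has points of $B$ on both sides.
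\end{Prop}

\begin{Pf}
Take affine coordinates $(x,z)$ in which $f_0=x\circ\pi$ and the lines are $z=z_i$, so that $o$ is at infinity. Away from the ball, $\pi$ is the pull-back under $z$ of a simple branched covering $h:C\to\pp^1$ with critical values $z_i$. In the space of conics consider the irreducible hypersurfaces of those which are singular, tangent to a given one of the lines, or pass through $o$. By Zariski's theorem, the loops in a generic pencil generate the fundamental group of the complement. Meridians of one hypersurface are conjugate. We may therefore find the vanishing cycles, up to the action of $G$, along any convenient paths of conics.

Start from $x^2=t-z$ with $t\gg0$. Its preimage $\Sigma$ is the double cover $x^2=t-h$ of $C$, branched over $B=h^{-1}\{t,\infty\}$. Join $t$ to $\infty$ by the real ray, and to the $z_i$ by further disjoint paths. The degeneration $x^2=t-sz$, $s\to0$, collapses the curves over the $n$ arcs $h^{-1}[t,\infty]$. Moving $t$ to $z_i$ collapses the curve over the arc along which two points of $h^{-1}(t)$ collide. Let $\Lambda$ be the union of all these arcs. It is obtained by deleting free segments from the preimage of a tree containing all the critical values of $h$, so its complement consists of discs. The points of $h^{-1}(\infty)$ have valence one. Hence every spanning tree contains $h^{-1}[t,\infty]$, off which $p$ is trivial.

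Let $C^\circ\subset C$ be the preimage of a disc containing the $z_i$ and missing $[t,\infty]$. Move the conic towards $o$ along one of its two sheets over this disc. The critical points over the ball then contribute the vanishing cycles of $f_0$, in one of the two lifts of $C^\circ$. Each component of a fibre of $f_0$ covers a line, so contains a base-point; this gives the last assertion.
\end{Pf}

\noindent Let $\iota$ be the covering involution. Let $\Delta$ be a disc neighbourhood of a spanning tree and $S_0=p^{-1}(\Delta)$. The complement $R=R_1\sqcup R_2$ of $S_0$ consists of two copies of $C\setminus\Delta$. The half-twists along the edges of the tree generate the braid group of $(\Delta,B)$, so $G$ contains the lift of this whole group.
\medskip

By \cite{La,AU}, conformal blocks may be computed in the Reshetikhin--Turaev theory, for which we refer to \cite{Tu,BHMV}. Let $k$ be odd and $r=k+2$. The level $k$ category is the product of the unitary modular category $\cC$ of even highest weights and the category with simple objects $0,k$. Accordingly the space of conformal blocks of $\Sigma$ is a tensor product $V\otimes U$, and $\rho_{SO(3),k}$ is the action on $V=V(\Sigma)$. For $k=1$ we have $V=\cc$. We use the following standard facts, with $k\geq3$ in (i)--(iv).
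\medskip

(i) The simple objects, or \emph{colours}, of $\cC$ are $a=0,2,\dots,k-1$. They are symmetrically self-dual, with dimensions and twists
$$d_a=\frac{\sin((a+1)\pi/r)}{\sin(\pi/r)},\qquad \theta_a=e^{2\pi i\,a(a+2)/4r}.$$
In particular $\theta_a^r=1$. The colour $v=k-1$ is the unique non-zero colour of least dimension. It satisfies $v\otimes v=0\oplus2$ and $\theta_v^4\neq1$.
\medskip

(ii) Cutting along disjoint curves decomposes $V$ as a sum, over their colourings $c$, of tensor products of the spaces $V(S;c)$ of the pieces. Write $P_a(\gamma)$ for the projector onto the part where $\gamma$ has colour $a$. The Dehn twist acts by $T_\gamma=\sum\theta_aP_a(\gamma)$. If $S$ is connected and has positive genus, then $V(S;c)\neq0$ for every $c$. (By fusing, one reduces to the one-holed torus, where a basis is indexed by the even integers in $[c/2,k-c/2]$.) If $\gamma,\gamma'$ meet once, the $S$-matrix of the torus gives
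\begin{equation}\label{angle}
P_0(\gamma)P_0(\gamma')P_0(\gamma)=\Big(\sum d_a^2\Big)^{-1}P_0(\gamma).
\end{equation}

(iii) For a surface $S$ with no closed component, the skein algebra of coloured ribbon graphs in $S\times I$ is $\Sk(S)=\bigoplus_c\End\, V(S;c)$. If $S\subset\Sigma$, it acts on $V$ through the decomposition in (ii), equivariantly for diffeomorphisms. Its commutant is the image of $\Sk(\Sigma\setminus S)$. By (ii), the action is faithful if every component of $\Sigma\setminus S$ has positive genus. If $\Sigma\setminus S$ consists of discs, the image is $\End\,V$.
\medskip

(iv) Tangles coloured by $v$ obey the Kauffman bracket relations, where $A^2=-e^{i\pi/r}$ is a primitive $r$-th root of unity. They span the morphisms between even tensor powers of $v$. All our links and tangles are framed and coloured by $v$. Each colour $a$ is a summand of $v^{\otimes a}$, so $\Sk(S)$ is spanned by links, which can be taken to run an even number of times over each handle. A simple closed curve acts by the \emph{curve operator} $Z(\gamma)=\sum2\cos((a+1)\pi/r)P_a(\gamma)$. Each $P_a(\gamma)$, and hence $T_\gamma$, is a polynomial in $Z(\gamma)$.
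\medskip

(v) The algebra $\End\,U$ has a basis of Heisenberg operators $J(x)$, $x\in H_1(\Sigma;\zz/2\zz)$. They are traceless for $x\neq0$, and $J(x)J(y)=(-1)^{x\cdot y}J(y)J(x)$ is a non-zero multiple of $J(x+y)$. The twist in $\gamma$ acts on $U$ with order dividing $4$, and generates the same algebra as $J([\gamma])$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hard Lefschetz}

The monodromy invariants in $H^1(\Sigma)$ are the classes which come from $X$. We shall see that, at odd levels, the invariant endomorphisms of the conformal blocks come only from $H^1(X;\zz/2\zz)$. Assume from now on that $n\geq5$, and until (\ref{odd}) that $k\geq3$ is odd.

We begin with a version of the theorem of Larsen and Rowell \cite{LR} relating BMW algebras to symmetric squares of Temperley--Lieb algebras. We include a proof of the form we need.

\begin{Lem}\label{square}
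Let $K=\Hom(0,v^{\otimes2m})$. The tensors $D\otimes D$, for $D$ a tangle in a ball with $2m$ endpoints, span $\mathrm{Sym}^2K$.
\end{Lem}

\begin{Pf}
Call linear combinations of such tensors \emph{diagonal}. If $m=2$ then $\dim K=2$, and a crossing and its two smoothings are pairwise non-proportional. This proves the claim in that case. Write $\omega$ for a generator of the corresponding line $\bigwedge^2K$.

In general, let $D_1,D_2$ be crossingless. Up to scalars, each is obtained from one fixed diagram by applying a word in the Temperley--Lieb generators. Concatenate the two words and replace every letter by a hole with four endpoints. Then $D_1$ and $D_2$ are two fillings of the same tangle with holes. So $D_1\otimes D_2$ is a combination of terms in which each hole contains either a diagonal tensor or $\omega$. Symmetrising kills the terms with an odd number of $\omega$'s. Joining the remaining $\omega$'s in pairs by tubes, we reduce to showing that two copies of $\omega$, side by side in a ball, form a diagonal tensor.

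Put $K_a=\Hom(a,v^{\otimes4})$. Regarded as an element of $\bigoplus_{a,b}\End(K_a\otimes K_b)$, this tensor is a multiple of the orthogonal projector onto $\bigwedge^2K_0$. The four-strand braid group acts unitarily on $\bigoplus K_a\otimes K_b$ by diagonal tensors. It is therefore enough to see that the character by which it acts on $\bigwedge^2K_0$ occurs only once.

The $i$-th generator acts on $K_a$ by $A(1-\varepsilon_i)-A^{-3}\varepsilon_i$, with $\varepsilon_i$ the Temperley--Lieb idempotent, and on $\bigwedge^2K_0$ by $-A^{-2}$. Since $A^4\neq-1$, a vector $w\in K_a\otimes K_b$ with this character satisfies
$$(\varepsilon_i\otimes1)w=(1\otimes(1-\varepsilon_i))w\quad\text{for all }i.$$
The non-zero $K_a$ are irreducible. So a non-zero $w$ is an isomorphism $K_a^*\to K_b$, unique up to scale, and the ranks of $\varepsilon_1$ on $K_a$ and $K_b$ add up to their common dimension. For $a=0,2,4$ the dimension and rank are $(2,1)$, $(3,1)$, $(1,0)$, the last being absent if $k=3$. Hence $a=b=0$.
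\end{Pf}

\begin{Prop}\label{symmetric}
The unital algebra $\cB$ generated by the $Z(\tilde e)$, for $e$ an edge of $\Lambda$, is the commutant $\End\,V^+\oplus\End\,V^-$ of $\iota$.
\end{Prop}

\begin{Pf}
Call a skein \emph{even} or \emph{odd} if $\iota$ acts on it by $+1$ or $-1$. The generators of $\cB$ are even. Since $\cB$ contains the $T_{\tilde e}$, and the braid group is transitive on arcs in $\Delta$, it contains $Z(\tilde\alpha)$ for every arc $\alpha\subset\Delta$.
\medskip

\noindent\emph{Step 1: the even elements of $\Sk(S_0)$ act by elements of $\cB$.}
Choose a disc $\Delta'\subset\Delta$ with $B\subset\partial\Delta'$. The surface $S_0$ retracts onto two copies of $\Delta'$ joined at the ramification points. So any link in $S_0\times I$ is isotopic to a link $[D_1,D_2]$, formed by placing in the two sheets tangles $D_1,D_2\subset\Delta'\times I$ with the same endpoints on $B\times I$. We have $\iota[D_1,D_2]=[D_2,D_1]$. By (\ref{square}) it suffices to show that $[D,D]\in\cB$ for all $D$.

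Draw $D$ as a diagram in $\Delta'$, in which the ends at each point of $B$ arrive from distinct directions and are ordered by height. We use induction on the number of ends, and then on the number of crossings. Two moves are available.

First, by the Kauffman relation in both sheets, changing a crossing of $D$ alters $[D,D]$ by $\pm(A^2-A^{-2})([D_0,D_0]-[D_\infty,D_\infty])$. The smoothings $D_0,D_\infty$ have fewer crossings.

Second, exchanging two ends of adjacent heights changes a single crossing of $[D,D]$, at the ramification point. One smoothing of this crossing joins the two ends within each sheet, so has the form $[D',D']$ with fewer ends. Eliminating the other smoothing, we see that the exchange multiplies $[D,D]$ by $A^{\pm2}$ and adds a multiple of $[D',D']$.

We may therefore assume that the components of $D$ lie in disjoint horizontal layers, so that $[D,D]$ is a product over the components. A closed component contributes a scalar, as does one with both ends at the same point of $B$. Any other component contributes a multiple of some $Z(\tilde\alpha)$. This proves Step 1.
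\medskip

\noindent\emph{Step 2: $\Sk(S_0)$ and the $Z(\tilde e)$ generate $\End\,V$.}
They generate a $*$-algebra, so we must show that any $\Pi$ commuting with them is a scalar. By (iii), $\Pi$ is represented by a skein in $R\times I$.

Let $e$ be an edge outside the spanning tree. Then $\tilde e$ consists of segments $e_i\subset R_i$ and two segments crossing $S_0$. Let $S_e$ be the union of $R$ and two bands along the latter. Its complement is the double cover of a disc with $2n-2$ branch points, which has genus $n-2>0$. By (iii), the commutator of $\Pi$ and $\tilde e$ vanishes already in $\Sk(S_e)$. Cutting $S_e\times I$ along the two discs transverse to the bands decomposes $\Sk(S_e)$ as a direct sum over pairs of colours. The $(v,v)$ summand is the skein space of $R\times I$ with four boundary points coloured $v$. Hence
\begin{equation}\label{slide}
\Pi\cdot(e_1\sqcup e_2)=(e_1\sqcup e_2)\cdot\Pi
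\end{equation}
holds in this relative skein space, the product being vertical stacking.

The union of $S_0$ and bands along all the $e_1,e_2$ has discs as its complement. So $\End\,V$ is spanned by links in this surface which run an even number of times over each band. By finger moves, we can make the numbers for $e_1$ and $e_2$ equal, for every $e$. We can then arrange that the link meets $R\times I$ in horizontal layers, each of the form $e_1\sqcup e_2$. By (\ref{slide}), $\Pi$ passes through the layers one at a time. Thus $\Pi$ is central in $\End\,V$.
\medskip

\noindent\emph{Step 3: parity.}
For each edge $e$, choose a disc in $\Delta\setminus e$ containing seven branch points. Its preimage $S$ has genus three and one boundary circle. A circle around four of the seven points lifts to curves $\delta,\iota\delta$, which cut $S$ into two pieces of genus one. By (ii), the odd element $Z(\delta)-Z(\iota\delta)$ is non-zero in every summand $\End\,V(S;c)$ of $\Sk(S)$. So $\iota$ acts on each of these matrix algebras as a non-trivial involution. It follows that $1=\sum_iw_i'w_i$ for some odd elements $w_i,w_i'\in\Sk(S)$. These commute with $Z(\tilde e)$.

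By Step 2, the commutant of $\iota$ is spanned by words $x_0Z_1x_1\cdots Z_lx_l$, in which the $Z_j$ are generators of $\cB$, each $x_j\in\Sk(S_0)$ is even or odd, and the number of odd letters is even. If $x_0$ is odd, write
$$x_0Z_1x_1=\sum_i(x_0w_i')Z_1(w_ix_1).$$
Continuing from left to right makes all the letters even. Step 1 now finishes the proof.
\end{Pf}

\begin{Cor}\label{full}
A unital $*$-subalgebra $\cA\subset\End\,V$ which contains the $Z(\tilde e)$ and is normalised by $G$ equals $\End\,V$. In particular, $G$ acts irreducibly on $V$ if $r$ is prime.
\end{Cor}

\begin{Pf}
By (\ref{symmetric}), the only alternative is $\cA=\cB$. Let $\nu$ be a curve of type (b) in (\ref{double}) lying over a non-separating curve. Then $T_\nu$ permutes $V^+$ and $V^-$. It has odd order, so it commutes with $\iota$, and $T_\nu=T_{\iota\nu}$. But $\Sigma\setminus(\nu\cup\iota\nu)$ is connected of positive genus. Hence some non-zero vector has colour $v$ on $\nu$ and $0$ on $\iota\nu$, contradicting $\theta_v\neq1$.

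If $r$ is prime the $\theta_a$ are distinct, so the algebra generated by $G$ contains the $Z(\tilde e)$.
\end{Pf}

\begin{Prop}\label{odd}
If $k$ is odd and $G$ acts irreducibly on $V$, then the conclusion of Theorem (A) holds.
\end{Prop}

\begin{Pf}
A twist acts on $V$ and on $U$ with coprime orders. Each of its two tensor factors is therefore a power of it. So the monodromy generates the tensor product of $\End\,V$ with the algebra generated by the $J([\gamma])$, for $\gamma$ a vanishing cycle. By (v), the commutant has as basis those $J(x)$ with $x$ orthogonal to all vanishing cycles. Under Poincar\'e duality these $x$ form the subgroup $H^1(X;\zz/2\zz)$ of $H^1(\Sigma;\zz/2\zz)$. It is isotropic, since $[\Sigma]=2[C]$. Thus the commutant is commutative, of dimension $|H^1(X;\zz/2\zz)|$. After rescaling, its basis elements form a representation of this group. The non-trivial ones are traceless, so all characters occur equally often.
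\end{Pf}

\noindent This proves (A) for $k+2$ prime and $n\geq5$. We turn to even levels. For even $k\geq4$, the representation of $\Gamma_g$ is already reducible \cite{AF}. Theorem (C) therefore follows from the next result, whose use of quadratic forms follows \cite{Sm}.

\begin{Prop}
The representation $\rho_{SU(2),2}\circ\rho_{X,f}$ is irreducible if and only if $H^1(X;\zz/2\zz)=0$ and either $X$ is not spin or $n\equiv2\pmod4$.
\end{Prop}

\begin{Pf}
We use $\zz/2\zz$ coefficients. The level two space is a sum of lines, indexed by the quadratic forms $q$ of Arf invariant zero refining the intersection pairing on $H_1(\Sigma)$ \cite[\S7]{BHMV}. The mapping class group permutes the lines. The eighth power of the twist in a non-separating curve $\gamma$ acts on them by $(-1)^{q(\gamma)}$.

If $H^1(X)\neq0$, then $G$ fixes some class $x\neq0$, and the value of $q(x)$ splits the representation. Suppose $H^1(X)=0$. The vanishing cycles then span $H_1(\Sigma)$, so the eighth powers of their twists separate the lines. Irreducibility is thus equivalent to transitivity on the forms of Arf invariant zero.

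For an edge $e$ outside the spanning tree, choose an arc $\alpha\subset\Delta$ with the same ends. The classes $z_e=[e+\alpha]$ span $H_1(C)\neq0$, which we identify with $H_1(R_1)$. Taking preimages gives
\begin{equation}\label{transfer}
[\tilde e]+[\tilde\alpha]=z_e+\iota z_e.
\end{equation}

Each curve of type (b) meets some $\tilde e$ an odd number of times. The $\tilde e$ are joined to one another by chains of curves meeting once. So all vanishing cycles are non-zero in $H_1(\Sigma)$, and $G$ acts irreducibly on this space. By McLaughlin \cite{Mc}, an irreducible subgroup of $Sp_{2g}(\zz/2\zz)$ generated by transvections is the whole group, an orthogonal group $O(q_0)$, or a symmetric group on $2g+1$ or $2g+2$ letters.

In the last case transvections correspond to pairs of letters, and the intersection number is the parity of the overlap. The standard chain of $2n-1$ arcs in $\Delta$ must give the pairs $\{1,2\},\dots,\{2n-1,2n\}$, and $[\tilde\alpha]$ gives a pair inside $\{1,\dots,2n\}$. No other pair has the same intersection numbers with the chain as this one. But $[\tilde e]$ does, by (\ref{transfer}), and it differs from $[\tilde\alpha]$ when $z_e\neq0$. So this case does not occur.

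An invariant form $q_0$ is one equal to $1$ on all vanishing cycles. By \cite{St}, it exists exactly when the complement of a regular fibre in the blow-up of $X$ at the base-points is spin. This means that $w_2$ of the blow-up is zero or dual to the fibre. As $[\Sigma]$ is even, that is equivalent to $w_2(X)=0$. If $X$ is not spin, the image of $G$ is therefore the symplectic group, which is transitive.

Let $X$ be spin, so that $n=[C]^2$ is even and the image is $O(q_0)$. If $q_0$ has Arf invariant zero, its line is invariant. Otherwise the forms of Arf invariant zero are $y\mapsto q_0(y)+x\cdot y$ with $q_0(x)=1$, and Witt's theorem gives transitivity. It remains to compute the Arf invariant.

By (\ref{transfer}), $q_0(z_e)=q_0(\iota z_e)$ for all $e$, so the contributions of $H_1(R_1)$ and $H_1(R_2)$ cancel. Their orthogonal complement is spanned by a chain $c_1,\dots,c_{2n-2}$ with $q_0(c_i)=1$. In the symplectic basis $c_1+c_3+\dots+c_{2i-1},\,c_{2i}$, the Arf invariant is $\sum_{i<n}i\equiv n/2$.
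\end{Pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Larsen--Wang}

Fix an odd $k\geq3$. Put $\cD=\cC^{\boxtimes4}$, and write $\sigma$ for its braiding. We will use the following law of large numbers, which is proved at the end of the section.

\begin{Thm}\label{lln}
Let $z,Y$ be objects of $\cD$ with $z$ simple. Suppose that the normalised partial trace of $W\in\End(z\otimes Y)$ over $z$ is a scalar $\lambda$. Let $W_j\in\End(z\otimes Y^{\otimes m})$ be the conjugate of $W\otimes1$ by $1_z\otimes\sigma_{Y,Y^{\otimes(j-1)}}\otimes1$. Then
$$\Big\|\frac1m\sum_{j=1}^mW_j-\lambda\Big\|\longrightarrow0\qquad\text{as }m\to\infty.$$
\end{Thm}

\noindent Let $\cA_2\subset\End(V\otimes V)$ be the $*$-algebra spanned by the diagonal action of $G$.

\begin{Prop}\label{projectors}
There is $N(k)\geq5$ such that, if $n\geq N(k)$, then $P_a(\tilde e)\otimes1+1\otimes P_a(\tilde e)\in\cA_2$ for every edge $e$ and colour $a$.
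\end{Prop}

\begin{Pf}
Choose the spanning tree to contain $e$. Take a row of disjoint arcs $e=\alpha_0,\alpha_1,\dots,\alpha_m$ in $\Delta$, where $m=n-1$, and put $\gamma_j=\tilde\alpha_j$. These curves cut $S_0$ into two copies of the same planar surface. Hence
\begin{equation}\label{slits}
V(S_0;b,b')=\Hom_{\cC\boxtimes\cC}\big(b\boxtimes b',\,M^{\otimes(m+1)}\big),\qquad M=\bigoplus_xx\boxtimes x.
\end{equation}
Exchanging two neighbouring arcs, keeping them parallel to themselves, gives an element of $G$. Up to an overall phase it acts by the braiding of $M$.

Let $\beta$ be the preimage of the segment joining $\alpha_0$ to $\alpha_1$, and set $H=(T_{\gamma_0}T_\beta)^3$. This is supported in the two-holed torus $S$ lying over a disc around $\alpha_0\cup\alpha_1$, so it acts through $\End(M\otimes M)$. It preserves $\gamma_0$, so it is a sum of elements $H_a\in\End((a\boxtimes a)\otimes M)$. We claim that the normalised partial trace of $H_a$ is a scalar $\lambda_a$ with
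\begin{equation}\label{modulus}
|\lambda_a|=1/d_a.
\end{equation}

Let $\partial$ bound a neighbourhood of $\gamma_0\cup\beta$. As a mapping class, $H$ reverses $\gamma_0$ and its square is the twist in $\partial$. On the pair of pants bounded by $\partial$ and the two sides of $\gamma_0$, it is therefore the half-twist exchanging those sides, composed with twists about them. So where $\gamma_0,\partial$ have colours $a,u$, it acts by $\mu_a\chi_u$. Here $|\mu_a|=1$, and $\chi_u$ is the eigenvalue of the braiding on $u\subset a\otimes a$.

Since $M$ is multiplicity-free, the normalised partial trace is a scalar on each $x\boxtimes x$. This scalar is
$$\frac{\mu_a}{d_a^2d_x^2}\sum_{u\subset a\otimes a}\chi_u\sum_{b,b'}d_bd_{b'}\,
\tr\big(P_a(\gamma_0)P_x(\gamma_1)P_u(\partial)\,\big|\,V(S;b,b')\big).$$
The trace is the squared modulus of an entry of the fusion matrix of the four-holed sphere $S\setminus\gamma_0$. It equals $d_xd_u|\tau|^2$, where $\tau$ is the normalised tetrahedral symbol with vertices $(a,b,x)$, $(a,b',x)$, $(a,a,u)$, $(b,b',u)$. Orthogonality of these symbols gives $\sum_{b'}d_ad_{b'}|\tau|^2=1$ for each $b\subset a\otimes x$. Moreover $\sum_{b\subset a\otimes x}d_b=d_ad_x$. The inner sum is thus $d_x^2d_u$, and the scalar is $\mu_ad_a^{-2}\sum d_u\chi_u$, independently of $x$. The last sum is the quantum trace of a crossing, which has modulus $d_a$. This proves (\ref{modulus}).

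Let $H^{(j)}\in G$ be the conjugate of $H$ by the braid which carries $\alpha_1$ past $\alpha_2,\dots,\alpha_j$. The average
$$\Theta=\frac1m\sum_{j=1}^mH^{(j)}\otimes H^{(j)}\in\cA_2$$
commutes with every $P_a(\gamma_0)\otimes P_{a'}(\gamma_0)$. Apply (\ref{lln}) to $W=H_a\boxtimes H_{a'}$ and $Y=M\boxtimes M$. On the image of this projector, $\Theta$ differs from a scalar of modulus $1/d_ad_{a'}$ by an error which tends to zero with $1/m$. The bound depends only on $k$ and $m$.

Next, $d_ad_{a'}$ determines the unordered pair $\{a,a'\}$. To see this, put $\zeta=A^2$, $\langle l\rangle=\zeta^l+\zeta^{-l}$, $j=a+1$ and $j'=a'+1$. Then
$$(\zeta-\zeta^{-1})^2d_ad_{a'}=\langle j+j'\rangle-\langle j-j'\rangle\neq0.$$
The Galois automorphism $\zeta\mapsto\zeta^2$ takes this number to $\langle j+j'\rangle^2-\langle j-j'\rangle^2$. So it determines both $\langle j+j'\rangle$ and $\langle j-j'\rangle$, hence $\{\pm j,\pm j'\}$ modulo $r$. As $j,j'$ are odd and lie in $(0,r)$, it determines $\{j,j'\}$.

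For large $m$, the blocks of $\Theta$ belonging to distinct unordered pairs therefore have disjoint spectra. The projectors onto these blocks are polynomials in $\Theta$, and the required operators are combinations of them.
\end{Pf}

\noindent We now prove Theorem (B). The last step of the argument is Larsen's alternative \cite{Ka}.

\begin{Thm}\label{dense}
If $n\geq N(k)$, the image of $G$ is dense in $PU(V)$.
\end{Thm}

\begin{Pf}
Let $\fg=\{x\in\End\,V\mid x\otimes1+1\otimes x\in\cA_2\}$. This is a Lie algebra, closed under adjoints and normalised by $G$. It contains every $P_a(\tilde e)$. By (\ref{full}) it acts irreducibly. So $\fg=\cc\oplus\fg_1\oplus\dots\oplus\fg_s$ and $V=V_1\otimes\dots\otimes V_s$, with $\fg_i$ simple and acting irreducibly on $V_i$.

A projector in $\fg$ acts on only one tensor factor, since otherwise it would have at least three eigenvalues. Non-zero projectors on different factors commute and have non-zero product. Hence the $P_a(\tilde e)$, for fixed $e$, act on a single factor. By (\ref{angle}) this factor is the same for two edges sharing exactly one vertex, and so for all edges. Thus $\cB$ acts on one factor. Its commutant is abelian by (\ref{symmetric}), so $s=1$.

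The irreducible representations of a simple Lie algebra in which some semisimple element has exactly two eigenvalues are classified in \cite{Se} and \cite[\S4]{Pi}. There are three possibilities:
\begin{itemize}
\item $\fg_1=\mathfrak{sl}(V)$;
\item $\fg_1$ has type $B$, $C$ or $D$, and the two eigenspaces have equal dimension;
\item $\fg_1=\mathfrak{sl}_l$ and $V=\bigwedge^j\cc^l$ with $2\leq j\leq l-2$, the element having multiplicities $1$ and $l-1$ on $\cc^l$.
\end{itemize}
Apply this to $P_0(\gamma)$, where $\gamma,\gamma'$ are curves of type (a) meeting once. By $v\otimes v=0\oplus2$ and (ii), the rank of $P_v(\gamma)$ exceeds that of $P_0(\gamma)$. This rules out the second case.

In the third case, after dualising $\cc^l$ if necessary, the image of $P_0(\gamma)$ is $w\wedge\bigwedge^{j-1}\cc^l$ for some vector $w$. The operator $T_\gamma T_{\gamma'}$ conjugates $P_0(\gamma)$ to $P_0(\gamma')$, and is a product of exponentials of elements of $\fg$. So the image of $P_0(\gamma')$ has the same form. As $j\geq2$, the two images intersect non-trivially, contradicting (\ref{angle}).

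Hence $\fg=\End\,V$, and the commutant of $G$ on $V\otimes V$ has dimension two. The same then holds on $V\otimes V^*$, so $G$ acts irreducibly on $\mathfrak{sl}(V)$. The Lie algebra of the closure of its image is thus zero or everything. It remains to show that the image is infinite.

Give $\gamma_0,\gamma_1,\gamma_2$ the colour $v$. By (\ref{slits}) and (ii), the group braiding $\alpha_0,\alpha_1,\alpha_2$ acts on a subspace of $V$ as the tensor square of its representation on the plane $\Hom(v,v^{\otimes3})$. On this plane the two generators give non-commuting elements of $PU(2)=SO(3)$. Their eigenvalue ratio is $-A^4$, so they have order $2r\geq10$. No finite subgroup of $SO(3)$ contains such a pair; compare \cite{Jo}.
\end{Pf}

\noindent With (\ref{odd}), this proves Theorem (A). The proof of (\ref{dense}) used only that $G$ contains the twists of type (a) and the twist in one lift of a non-separating curve of $C^\circ$. Take $C$ to be a torus and $h$ any simple covering of degree $n=g-1$. Then the argument applies to $G=\Gamma_g$. The twists in $\Gamma_g$ generate $\End\,U$, so (\ref{mcg}) follows as in (\ref{odd}).
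\medskip

It remains to prove (\ref{lln}). An algebra $L$ in a braided fusion category is \emph{connected \'etale} if it is commutative and separable and $\Hom(\mathbf 1,L)=\cc$ \cite{DMNO}. We use two known results. For odd $k$, the category $\cC$ has no such algebra except $\mathbf 1$, by the ADE classification \cite{KO}; see \cite[\S6.4]{DMNO}. If two categories both have this property, then any non-trivial connected \'etale algebra in their product comes from a braiding-reversing equivalence between non-trivial fusion subcategories of the factors \cite[Theorem 3.6]{DNO}.

\begin{Lem}\label{aniso}
For every $l\geq1$, the only connected \'etale algebra in $\cC^{\boxtimes l}$ is $\mathbf 1$.
\end{Lem}

\begin{Pf}
For $a\neq0$ we have $2\subset a\otimes a$, so every non-zero colour generates $\cC$. By induction on $l$, a non-trivial algebra would give a braiding-reversing embedding $\cC\to\cC^{\boxtimes(l-1)}$. The image of $v$ has dimension $d_v$, so it is the object $v$ of one factor. The square of the braiding acts on $0\subset v\otimes v$ by $\theta_v^{-2}$. Hence $\theta_v^4=1$, contrary to (i).
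\end{Pf}

\noindent We will show that a failure of (\ref{lln}) would produce such an algebra. The idea that the order parameters of a state on a spin chain form an algebra object is familiar from the theory of anyon condensation; see \cite{EJ,CDTY}. We construct the algebra directly, from the mean ergodic theorem.
\medskip

\begin{Pf}[Proof of (\ref{lln})]
\emph{Local operators.} For a finite interval $I\subset\zz$ and an object $y$, let $\cO_I(y)=\Hom(y\otimes Y^{\otimes I},Y^{\otimes I})$. Extend $I$ to the right by $P\mapsto P\otimes1$, and to the left by $P\mapsto(1\otimes P)(\sigma_{y,Y}\otimes1)$. These are commuting isometries. Let $\cO(y)$ be the direct limit and $s$ the shift to the right.

For $P\in\cO(y)$ and $u:y'\to y$, write $P\circ u=P(u\otimes1)$. For $Q\in\cO(w)$, put $P\cdot Q=P(1_y\otimes Q)\in\cO(y\otimes w)$. This product is associative and compatible with the extensions. Naturality of the braiding gives
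\begin{equation}\label{exchange}
P\cdot Q=(Q\cdot P)\circ\sigma_{y,w}\quad\text{if $P$ is supported to the right of $Q$.}
\end{equation}

By semisimplicity, $W$ is a finite sum of terms $(1_z\otimes O)(u\otimes1_Y)$, with $c$ simple, $u:z\to z\otimes c$ and $O\in\cO_{\{0\}}(c)$. The terms with $c=\mathbf 1$ add up to the normalised partial trace $\lambda$. Again by naturality, $W_j$ is the same sum with $O$ replaced by $s^jO\in\cO_{[1,m]}(c)$. Put $O_m=\frac1m\sum_{j=1}^ms^jO$. We must show that $\|O_m\|\to0$ when $c\neq\mathbf 1$.
\medskip

\noindent\emph{Invariant vectors.} Let $\phi$ be an extremal shift-invariant state on the $C^*$-completion of $\cO(\mathbf 1)$. Form a Hilbert space from $\cO(y)$ using the semi-definite product $\langle P,Q\rangle=\phi(PQ^*)$. The operations $\xi\mapsto\xi\cdot Q$ and $\xi\mapsto\xi\circ u$ are bounded, and $s$ acts unitarily. Let $F(y)$ be the space of $s$-fixed vectors and $E$ the orthogonal projection onto it. Then $E$ commutes with $\circ\,u$, and $E\cO(y)$ is dense in $F(y)$. By (\ref{exchange}), $\cO(\mathbf 1)$ is asymptotically abelian. So extremality gives $F(\mathbf 1)=\cc\Omega$, where $\Omega$ is the class of the identity \cite[Theorem 4.3.17]{BR}.

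For $\xi\in F(x)$ put $\xi*P=E(\xi\cdot P)$. The mean ergodic theorem gives
$$(\xi*P)*Q=\lim_{m\to\infty}\frac1m\sum_{j=1}^mE(\xi\cdot s^jP\cdot Q).$$
Apply (\ref{exchange}) for large $j$, and use $E(\xi\cdot Q\cdot s^jP)=E(\xi\cdot s^{-j}Q\cdot P)$. The ergodic theorem for $s^{-1}$ then yields
\begin{equation}\label{commute}
(\xi*P)*Q=((\xi*Q)*P)\circ(1_x\otimes\sigma_{y,w}).
\end{equation}
In particular $EP*Q=(EQ*P)\circ\sigma_{y,w}$. Applying (\ref{commute}) twice gives, for $P'\in\cO(y')$,
\begin{equation}\label{assoc}
(EQ*P)*P'=((EP*P')*Q)\circ\sigma_{w,y\otimes y'}.
\end{equation}

\noindent\emph{Finiteness.} Let $c$ be simple. Choose $\cup:\mathbf 1\to c\otimes c$ so that $\cup$ and $\cap=\cup^*$ satisfy the zigzag identities. Then $\cap\cup=d_c$ and $\sigma_{c,c}\cup=\theta_c^{-1}\cup$. For $P\in\cO(c)$ put $P^\dagger=(\cap\otimes1)(1_c\otimes P^*)\in\cO(c)$. We have $P^{\dagger\dagger}=P$ and $P^*=(1_c\otimes P^\dagger)(\cup\otimes1)$. So the map $\pi_P:F(x)\to F(x\otimes c)$, $\xi\mapsto\xi*P$, has adjoint
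$$\pi_P^*\eta=(\eta*P^\dagger)\circ(1_x\otimes\cup).$$
For $x=\mathbf 1$ this says that
\begin{equation}\label{pairing}
(\eta*P^\dagger)\circ\cup=\langle\eta,EP\rangle\,\Omega\qquad\text{for }\eta\in F(c).
\end{equation}
From (\ref{pairing}) and (\ref{commute}) we get $\|EP^\dagger\|^2=\theta_c^{-1}\|EP\|^2$. Hence $\theta_c=1$ if $F(c)\neq0$, and $\|EP^\dagger\|=\|EP\|$. From (\ref{assoc}) and (\ref{pairing}) we get $\pi_{P'}^*\pi_P=\langle EP,EP'\rangle$ on $F(x)$, for $P,P'\in\cO(c)$.

Suppose that $EP_1,\dots,EP_l$ are orthonormal in $F(c)$. Then the maps $\pi_{P_i}:F(c)\to F(c\otimes c)$ are isometries with orthogonal ranges. The vector $\Omega\circ\cap$ has squared norm $d_c$, and $\pi_{P_i}^*(\Omega\circ\cap)=EP_i^\dagger$ is a unit vector. Bessel's inequality gives $l\leq d_c$. So every $F(y)$ is finite-dimensional and equal to $E\cO(y)$.
\medskip

\noindent\emph{The algebra.} We can now write $F(y)=\Hom(y,L)$ for an object $L$ of $\cD$. By (\ref{commute}), the rule $(EP)(EQ)=EP*Q$ is well defined and commutative. It is natural in both objects, has unit $\Omega$, and is associative by (\ref{assoc}). Thus $L$ is a connected commutative algebra with trivial twist. By (\ref{pairing}), the pairing $L\otimes L\to L\to\mathbf 1$ is non-degenerate, so $L$ is a symmetric Frobenius algebra. Comultiplication followed by multiplication is a bimodule map, hence a scalar by connectedness, and the scalar is $\dim L>0$. So $L$ is separable. By (\ref{aniso}), $L=\mathbf 1$.
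\medskip

\noindent\emph{Convergence in norm.} Let $c\neq\mathbf 1$. We have shown that $\phi(O_lO_l^*)\to\|EO\|^2=0$ as $l\to\infty$, for every extremal invariant state. By ergodic decomposition and dominated convergence, the limit is zero for every invariant state.

Suppose that $\|O_m\|\geq\epsilon>0$ for infinitely many $m$, and choose states $\psi_m$ with $\psi_m(O_mO_m^*)\geq\epsilon^2$. Let $\phi$ be a weak-$*$ limit point of the states $\frac1m\sum_{j=1}^m\psi_m\circ s^j$. It is invariant. For fixed $l$,
$$\Big\|O_m-\frac1m\sum_{j=1}^ms^jO_l\Big\|\leq\frac{2l\|O\|}{m}.$$
Since $P\mapsto\psi_m(PP^*)$ is convex, it follows that $\phi(O_lO_l^*)\geq\epsilon^2$ for all $l$. This is a contradiction.
\end{Pf}

\noindent We close with the question of Tyurin discussed in \cite{Sm}. It asks whether, at level one, the monodromy preserves the bundles restricted from a projective surface $X$, viewed as points of the projectivised dual of the conformal blocks. At odd levels $k\geq3$, with $n\geq N(k)$, no non-empty set of semistable $SU(2)$ bundles on $\Sigma$ is preserved. Indeed, by (\ref{dense}) and the proof of (\ref{odd}), the Zariski closure of the monodromy contains $PGL(V)\otimes1$. The orbits of this group have dimension at least $\dim V-1\geq2^g-1$, whereas the moduli space of bundles has dimension $3g-3$.

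\end{document}
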